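\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cc}{\mathbf c}
\begin{document}

\title{Traces of bounded entropy solutions of $2\times2$ systems of conservation laws, and applications to uniqueness for $BV$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small $BV$ solutions of genuinely nonlinear $2\times2$ systems are unique and stable among entropy solutions that are merely bounded and measurable. No trace property is assumed. For a general system the competing solution is required to have small amplitude. It can be large under a sign condition on the flux, which holds for the isentropic Euler system away from vacuum.
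\end{abstract}

\section{Introduction}
We consider systems of two conservation laws in one space variable,
\begin{equation}\label{e:cl}
\partial_t u+\partial_x f(u)=0 .
\end{equation}
Here $u$ takes values in an open convex set $\mathcal V\subseteq\R^2$ and $f:\mathcal V\to\R^2$ is smooth. We always assume the following.
\begin{itemize}
\item[(H1)] $Df$ has real eigenvalues $\lambda_1<\lambda_2$. There is a smooth diffeomorphism $w=(w_1,w_2)$ from $\mathcal V$ onto an open set such that $\nabla w_i\,Df=\lambda_i\nabla w_i$ and $\partial\lambda_i/\partial w_i>0$ for $i=1,2$.
\item[(H2)] There are smooth functions $\eta_*,q_*$ on $\mathcal V$ with $\nabla q_*=\nabla\eta_*Df$ and $D^2\eta_*>0$.
\end{itemize}
Every strictly hyperbolic, genuinely nonlinear $2\times2$ system satisfies these assumptions in a small ball around any given state, see~\cite{Daf,Lax}.

Fix $d\in\mathcal V$. If $\bar u-d\in L^1$ has small total variation, the Cauchy problem with datum $\bar u$ has a global solution $S_t\bar u$, where $S$ is a Lipschitz semigroup~\cite{BC,Glimm}. This solution is unique among entropy solutions whose total variation stays small~\cite{BDL,BG}. On the other hand, the solutions provided by compensated compactness~\cite{DiP} come with an $L^\infty$ bound only. Whether a bounded entropy solution with datum $\bar u$ can differ from $S_t\bar u$ is a long-standing question.

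The relative entropy method rules this out as long as $S_t\bar u$ is Lipschitz continuous, see~\cite{Daf}. In the presence of shocks, the closest result is due to Chen, Krupa and Vasseur~\cite{CKV}. Under structural assumptions on $f$, they prove uniqueness among bounded solutions that satisfy one entropy inequality and have the \emph{strong trace property}: for every Lipschitz curve $h$ there are functions $u^\pm$ such that
\begin{equation}\label{e:stp}
\lim_{r\to0^+}\int_0^T\operatorname*{ess\,sup}_{0<y<r}|u(t,h(t)\pm y)-u^\pm(t)|\,dt=0 .
\end{equation}
This is an a priori regularity assumption on the competing solution, and to our knowledge it has remained open whether it can be removed. Traces are known to exist for genuinely nonlinear scalar equations~\cite{DOW,Vas}. Golding~\cite{Gol} obtained them for the isentropic Euler system with $\gamma=3$, in a form weaker than~\eqref{e:stp} which did not yield uniqueness. See~\cite{BMV,CFK,KMOV} for related recent work.

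In this paper we prove uniqueness without any regularity assumption, for the following class of solutions. Given a compact set $K\subseteq\mathcal V$, we call \emph{entropy pair} a couple $E=(\eta,q)$ of smooth functions, defined in a neighbourhood of $K$, such that $\nabla q=\nabla\eta\,Df$.

\begin{definition}\label{d:sol}
A measurable function $u:(0,T)\times\R\to K$ is an \textbf{entropy solution} if it satisfies~\eqref{e:cl} and
\begin{equation}\label{e:ei}
\partial_t\eta(u)+\partial_xq(u)\le0
\end{equation}
in the sense of distributions, for every entropy pair with $D^2\eta>0$ on $K$. Its initial datum $u(0)$ is the weak$^*$ limit of $u(t)$ as $t\to0^+$.
\end{definition}

We write $f(v|v')=f(v)-f(v')-Df(v')(v-v')$. Our main result is the following.

\begin{theorem}\label{t:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $d$ be an interior point of the compact set $K\subseteq\mathcal V$. Suppose that one of the following conditions holds:
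\begin{itemize}
\item[(a)] $K\subseteq B_{r_0}(d)$, where $r_0>0$ is a constant depending only on $f$, $\eta_*$ and $d$;
\item[(b)] $\nabla w_i(v')\cdot f(v|v')\ge0$ for $i=1,2$, every $v\in K$ and every $v'$ in a neighbourhood of $d$.
\end{itemize}
Then there is $\eps>0$ with the following property. If $\bar u-d\in L^1(\R)$ and $\TV\bar u\le\eps$, every entropy solution with values in $K$ and initial datum $\bar u$ coincides with $S_t\bar u$.

Moreover, if $u_n$ are entropy solutions with values in $K$ and $u_n(0)\to\bar u$ in $L^1_\loc$, then $u_n(t)\to S_t\bar u$ in $L^1_\loc$ for every $t\in[0,T]$.
\end{theorem}

Case (a) applies to every strictly hyperbolic, genuinely nonlinear $2\times2$ system. Condition (b) is a form of a convexity assumption made in~\cite{CKV}, and we need no hypothesis on the global shape of the shock curves. Note that Theorem~\ref{t:main} does not contain the result of~\cite{CKV}, which uses a single entropy and, for gas dynamics, allows vacuum.

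Our use of normal traces parallels the approach of Choudhury, Crippa and Spinolo~\cite{CCS} to the Keyfitz and Kranzer system on a bounded domain. They describe the solution through a \emph{nearly incompressible} vector field, that is, a bounded field which carries a nonnegative, bounded, conserved density. They interpret boundary values as normal traces of measure-divergence fields, and they obtain uniqueness from the fact that these traces are compatible with nonlinear functions of the solution~\cite{ACM}. In their setting this compatibility comes from the $BV$ regularity of the field. No such regularity is available for~\eqref{e:cl}. However, the entropies provide several nearly incompressible fields for every blow-up of $u$, and genuine nonlinearity orders their velocities. This leads to the following trace theorem.

\begin{theorem}\label{t:trace}
Assume {\rm(H1)}. Let $\Omega\subseteq\R^2$ be a bounded open set with Lipschitz boundary and outer normal $\vec n$. Let $u:\Omega\to K$ be measurable, and assume that $\Div E(u)$ is a finite measure in $\Omega$ for every entropy pair $E$. Then there is a measurable function $u^\partial:\partial\Omega\to K$ such that
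\begin{equation}\label{e:trace}
\lim_{r\to0^+}\frac1{r^2}\int_{\Omega\cap B_r(P)}|u-u^\partial(P)|\,dx\,dt=0\qquad\text{for $\mathcal H^1$-a.e. }P\in\partial\Omega .
\end{equation}
Also, for every entropy pair $E$,
\begin{equation}\label{e:renorm}
\Tr(E(u),\partial\Omega)=E(u^\partial)\cdot\vec n\qquad\text{$\mathcal H^1$-a.e. on }\partial\Omega .
\end{equation}
\end{theorem}

The proof combines the blow-up method of~\cite{DOW,Vas} with a Liouville theorem due to Ancona, Marconi and Talamini~\cite{AMT}, which we prove for Young measures by adapting their argument. What we add is a reflection that turns two blow-ups in a half-plane into a solution in the whole plane. Theorem~\ref{t:trace} is thus a short step from~\cite{AMT}.

The main difficulty is that~\eqref{e:trace} is weaker than~\eqref{e:stp}, which we do not prove. In the method of $a$-contraction with shifts~\cite{KV,LV}, each shock of the reference solution is moved along a Filippov solution of an ODE driven by $u$. The supremum in~\eqref{e:stp} is used to identify the speed of this curve. We construct the shift instead by a discrete minimization scheme. At most steps of the scheme, either the limit curve is close and Theorem~\ref{t:trace} applies, or almost no entropy is dissipated and the Liouville theorem applies.

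The idea of comparing $u$ with a weighted family of shifted fronts is taken from~\cite{CKV}, and our weights are similar to those in~\cite{BLY}. The pointwise inequality for small shocks, Lemma~\ref{l:shock}, is a version of an estimate of Golding, Krupa and Vasseur~\cite{GKV}. We include a proof because our assumptions are different.

\subsection*{Paper outline}
Known results are recalled in \S~\ref{s:prel}. The Liouville theorem is proved in \S~\ref{s:liou} and Theorem~\ref{t:trace} in \S~\ref{s:trace}. The proof of Theorem~\ref{t:main} occupies \S~\ref{s:front}, which deals with a single front, and \S~\ref{s:uni}. In \S~\ref{s:euler} we apply it to gas dynamics.

\subsection*{Notation}
\begin{itemize}
\item $\Div$: the divergence in the variables $(t,x)$, so that $\Div E(u)=\partial_t\eta(u)+\partial_xq(u)$.
\item $E\wedge E'=\eta q'-\eta'q$, where $E=(\eta,q)$ and $E'=(\eta',q')$.
\item $E_*=(\eta_*,q_*)$: the pair in (H2).
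\item $\eta_*(v|v')=\eta_*(v)-\eta_*(v')-\nabla\eta_*(v')\cdot(v-v')$.
\item $q_*(v|v')=q_*(v)-q_*(v')-\nabla\eta_*(v')\cdot(f(v)-f(v'))$.
\item $F_s(v|v')=q_*(v|v')-s\,\eta_*(v|v')$.
\item $\Gamma_h$: the curve $x=h(t)$. The measure $dt\llcorner\Gamma_h$ is the image of $dt$ under $t\mapsto(t,h(t))$.
\item $\sigma^+,\sigma^-$: the positive and negative parts of a number $\sigma$.
\item $C$: a constant whose value may change from line to line.
\end{itemize}

\section{Preliminary results}\label{s:prel}
We begin with normal traces, see~\cite{ACM} and~\cite[\S~2]{CCS}. Let $\Omega\subseteq\R^2$ be bounded, open and Lipschitz. Let $X\in L^\infty(\Omega;\R^2)$, and assume that $\Div X$ is a finite measure in $\Omega$. Then there is $\Tr(X,\partial\Omega)\in L^\infty(\partial\Omega)$ such that
\begin{equation}\label{e:gg}
\int_\Omega\nabla\varphi\cdot X\,dx\,dt+\int_\Omega\varphi\,d(\Div X)=\int_{\partial\Omega}\varphi\,\Tr(X,\partial\Omega)\,d\mathcal H^1\qquad\forall\,\varphi\in C_c^\infty(\R^2).
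\end{equation}
If $\Div X\le0$, this measure is automatically finite. To see this, test with cut-off functions that increase to $\mathbf 1_\Omega$ and have gradients bounded in $L^1$.

For an entropy solution $u$ we set $\nu=-\Div E_*(u)\ge0$. Given an entropy pair $E$, the pairs $C_EE_*\pm E$ satisfy~\eqref{e:ei} if $C_E$ is large. Hence
\begin{equation}\label{e:dom}
|\Div E(u)|\le C_E\,\nu .
\end{equation}
We fix a countable set $\mathcal F$ of entropy pairs that is dense in the set of all entropy pairs, with respect to uniform convergence on $K$.

\begin{remark}\label{r:dense}
We shall use~\eqref{e:ei} only for $E_*$ and for $C_EE_*\pm E$ with $E\in\mathcal F$. Likewise, the proof of Theorem~\ref{t:trace} uses the assumption only for $E\in\mathcal F$, and gives~\eqref{e:renorm} for every pair such that $\Div E(u)$ is a finite measure.
\end{remark}

The next statement combines the theorem on Young measures, Murat's lemma and the div-curl lemma, see~\cite{Daf,Tar}.

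\begin{theorem}\label{t:cc}
Let $O\subseteq\R^2$ be open. Let $u_n$ be functions with values in $K$ that are defined, for $n$ large, on any given open set $O'\subset\subset O$. Assume that $|\Div E(u_n)|(O')$ is bounded for every such $O'$ and every $E\in\mathcal F$. Then there are a subsequence and a measurable family $\{\pi_P\}_{P\in O}$ of probability measures on $K$ such that $g(u_n)$ converges weakly$^*$ to $\langle\pi,g\rangle$, locally in $O$, for every $g\in C(K)$. Moreover,
\begin{equation}\label{e:comm}
\langle\pi,E\rangle\wedge\langle\pi,E'\rangle=\langle\pi,E\wedge E'\rangle\quad\text{a.e., for all }E,E'\in\mathcal F.
\end{equation}
If $\pi_P=\delta_v$ for a.e.\ $P$, the subsequence converges to $v$ in $L^1_\loc(O)$.
\end{theorem}

We now recall some facts on small waves near $d$, see~\cite{Bre,Daf}. Let $r_1,r_2$ be eigenvectors of $Df$, orthonormal with respect to $D^2\eta_*$ and oriented so that $\nabla\lambda_i\cdot r_i>0$. The dual basis $\ell_i=D^2\eta_*\,r_i$ consists of positive multiples of the $\nabla w_i$. We set
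\[
\mu=\nabla\lambda_1\cdot r_1=\ell_1\cdot D^2f(r_1,r_1)>0 .
\]
If $f(v')-f(v)=s(v'-v)$, the entropy production of the jump from $v$ to $v'$ is
\[
\mathcal D(v,v',s)=q_*(v')-q_*(v)-s\big(\eta_*(v')-\eta_*(v)\big).
\]
Every small jump lies on one of two Hugoniot curves, and on the $i$-th curve $s$ is close to $\lambda_i(v)$. The first curve has a smooth parametrization $v'=Z(\theta,v)$, $s=s(\theta,v)$ such that
\begin{equation}\label{e:hug}
Z=v-\theta r_1(v)+O(\theta^2),\qquad s=\lambda_1(v)-\tfrac12\mu(v)\theta+O(\theta^2),\qquad\mathcal D=-\theta^3g(\theta,v).
\end{equation}
Here $g$ is smooth and $g(0,v)=\mu(v)/12$.

We denote by $\Psi_i(\sigma,v)$ the Lax curves. For $\sigma\ge0$ (rarefactions) they are the integral curves of $r_i$. For $\sigma<0$ (shocks) they are the admissible halves of the Hugoniot curves, with $\Psi_1(-\theta,v)=Z(\theta,v)$. Two nearby states are joined by a unique $1$-wave followed by a $2$-wave.

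Suppose that two states are joined by two consecutive waves with strengths $\sigma',\sigma''$, and let $\hat\sigma_i$ be the sum of those strengths that belong to the family $i$. Glimm's interaction estimate states that the strengths $\sigma_1,\sigma_2$ in the solution of the Riemann problem satisfy
\begin{equation}\label{e:glimm}
|\sigma_1-\hat\sigma_1|+|\sigma_2-\hat\sigma_2|\le C_1|\sigma'\sigma''| .
\end{equation}

Since $\mathcal V$ is convex, there are constants $C$ and $\hat\lambda$ such that, for all $v,v'\in K$,
\begin{equation}\label{e:rel}
\begin{gathered}
C^{-1}|v-v'|^2\le\eta_*(v|v')\le C|v-v'|^2,\\
|q_*(v|v')|\le\hat\lambda\,\eta_*(v|v'),\qquad|f(v)-f(v')|\le\hat\lambda|v-v'| .
\end{gathered}
\end{equation}
Finally, we need the uniqueness theorem in the class $BV$.

\begin{theorem}[\cite{BG}, see also~\cite{BDL}]\label{t:bg}
There is $\eps_*>0$ with the following property. Let $u$ be a distributional solution of~\eqref{e:cl} with $\Div E_*(u)\le0$. Assume that $t\mapsto u(t)-d$ is Lipschitz continuous from $[0,T]$ to $L^1(\R)$ and that $\TV u(t)\le\eps_*$ for every $t$. Then $u(t)=S_tu(0)$.
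\end{theorem}

\section{Nearly incompressible fields and a Liouville theorem}\label{s:liou}
Following~\cite{CCS}, we say that $b\in L^\infty(\R^2)$ is nearly incompressible with density $\rho$ if $0\le\rho\in L^\infty(\R^2)$ and $\partial_t\rho+\partial_x(\rho b)=0$. In this case there is a Lipschitz \emph{potential} $\phi$ with $\partial_x\phi=\rho$ and $\partial_t\phi=-\rho b$.

\begin{lemma}\label{l:level}
Let $b,\rho,\phi$ be as above, with $\rho\not\equiv0$, and let $\mathcal N\subseteq\R^2$ be negligible. For a.e.\ $c\in(\inf\phi,\sup\phi)$ there is a Lipschitz function $\gamma:\R\to\R$ such that $\phi(t,\gamma(t))\equiv c$ and, for a.e.\ $t$,
\[
(t,\gamma(t))\notin\mathcal N,\qquad\rho(t,\gamma(t))>0,\qquad\dot\gamma(t)=b(t,\gamma(t)).
\]
\end{lemma}
\begin{proof}
Let $M=\|b\|_{L^\infty}$. Since $|\partial_t\phi|\le M\partial_x\phi$, we have $\phi(t',x')\ge\phi(t,x)$ whenever $x'-x\ge M|t'-t|$. Hence $\gamma_c(t)=\inf\{x:\phi(t,x)>c\}$ is finite and $M$-Lipschitz, and $\phi(t,\gamma_c(t))=c$.

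We enlarge $\mathcal N$ to a negligible Borel set outside of which $\phi$ is differentiable with gradient $(-\rho b,\rho)$. For a.e.\ $t$, the Lipschitz function $\phi(t,\cdot)$ maps the set $\{x:(t,x)\in\mathcal N\text{ or }\rho(t,x)=0\}$ to a negligible set. By Fubini's theorem, the first two properties hold for a.e.\ $c$ and a.e.\ $t$. The third follows by differentiating the identity $\phi(t,\gamma_c(t))=c$.
\end{proof}

The fields we need come from the discontinuous entropies of Perthame and Tzavaras~\cite{PT}. In the rest of this section we identify a state with its coordinates $w$, and we write $\partial_i=\partial/\partial w_i$. Entropy pairs are then the solutions of $\partial_iq=\lambda_i\partial_i\eta$, $i=1,2$.

\begin{lemma}\label{l:sing}
There are entropy pairs $(\Theta_\xi,\Xi_\xi)$, depending smoothly on $\xi\in\R$, and a constant $c_0>0$ such that
\begin{equation}\label{e:sing}
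\Theta_\xi\ge c_0,\qquad\partial_\xi\big(\Xi_\xi/\Theta_\xi\big)\ge c_0\qquad\text{on }K\cap\{|w_1-\xi|\le c_0\}.
\end{equation}
Moreover, $\mathbf 1_{\{w_1>\xi\}}(\Theta_\xi,\Xi_\xi)$ and $\mathbf 1_{\{w_1<\xi\}}(\Theta_\xi,\Xi_\xi)$ are pointwise limits on $K$ of uniformly bounded sequences of entropy pairs.
\end{lemma}
\begin{proof}
Using a cut-off function, we extend $\lambda_1<\lambda_2$ smoothly from a neighbourhood of $w(K)$ to $\R^2$. Let $\Theta_\xi$ be the solution on $\R^2$ of the linear Goursat problem
\[
\partial_2(\lambda_1\partial_1\Theta)=\partial_1(\lambda_2\partial_2\Theta),\qquad\Theta(w_1,0)=1,\qquad\Theta(\xi,w_2)=\exp\int_0^{w_2}\frac{\partial_2\lambda_1}{\lambda_2-\lambda_1}(\xi,s)\,ds .
\]
Let $\Xi_\xi$ be its flux, normalized by $\Xi_\xi(\xi,0)=\lambda_1(\xi,0)$.

On the line $w_1=\xi$ we have $\Theta_\xi>0$ and $\partial_2(\Xi_\xi-\lambda_1\Theta_\xi)=0$. Hence the ratio $s_\xi=\Xi_\xi/\Theta_\xi$ equals $\lambda_1$ on this line, and $\partial_1s_\xi=(\lambda_1-s_\xi)\partial_1\Theta_\xi/\Theta_\xi$ vanishes there. Differentiating the identity $s_\xi(\xi,w_2)=\lambda_1(\xi,w_2)$, we get $\partial_\xi s_\xi=\partial_1\lambda_1$ at $w_1=\xi$. Now~\eqref{e:sing} follows from (H1) by compactness.

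Since $\Xi_\xi=\lambda_1\Theta_\xi$ at $w_1=\xi$, the integral $\int_{-\infty}^{w_1}\varphi(\zeta)(\Theta_\zeta,\Xi_\zeta)\,d\zeta$ is an entropy pair for every $\varphi\in C_c^\infty(\R)$. Taking probability densities $\varphi$ supported in $(\xi,\xi+1/n)$, we obtain the first limit. The second is obtained in the same way, with $\int_{w_1}^{\infty}$ and supports in $(\xi-1/n,\xi)$.
\end{proof}

\begin{proposition}\label{p:liou}
Let $\{\pi_P\}_{P\in\R^2}$ be a measurable family of probability measures on $K$. Assume that it satisfies~\eqref{e:comm} and that $\Div\langle\pi,E\rangle=0$ in $\R^2$ for every $E\in\mathcal F$. Then there is $v\in K$ such that $\pi_P=\delta_v$ for a.e.\ $P$.
\end{proposition}
\begin{proof}
By density and dominated convergence, both assumptions extend to the discontinuous pairs of Lemma~\ref{l:sing}. Let $\Sigma\subseteq K$ be the smallest closed set such that $\pi_P(\Sigma)=1$ for a.e.\ $P$. We show that $w_1$ is constant on $\Sigma$. The same argument applies to $w_2$, and this gives the conclusion.

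Assume by contradiction that $\underline w=\min_\Sigma w_1<\overline w=\max_\Sigma w_1$. Choose $\underline w<\xi_0<\xi_1<\xi_2<\overline w$ with $\xi_0-\underline w\le c_0$ and $\overline w-\xi_1\le c_0$, and set
\[
E_0=\mathbf 1_{\{w_1<\xi_0\}}(\Theta_{\xi_0},\Xi_{\xi_0}),\qquad E_k=\mathbf 1_{\{w_1>\xi_k\}}(\Theta_{\xi_k},\Xi_{\xi_k}),\quad k=1,2 .
\]
By~\eqref{e:sing} we can write $\langle\pi,E_k\rangle=(\rho_k,\rho_kb_k)$ for $k=0,1,2$, where $b_k$ is nearly incompressible with density $\rho_k\not\equiv0$. Let $\phi_k$ be the potentials.

On $\Sigma$ we have $E_0\wedge E_1=E_0\wedge E_2=0$, because the supports are disjoint. Also, \eqref{e:sing} gives $E_1\wedge E_2\ge c\,\mathbf 1_{\{w_1>\xi_2\}}\Theta_{\xi_2}$ with $c=c_0^2(\xi_2-\xi_1)$. By~\eqref{e:comm},
\begin{equation}\label{e:order}
\rho_0\rho_1(b_1-b_0)=\rho_0\rho_2(b_2-b_0)=0,\qquad\rho_1\rho_2(b_2-b_1)\ge c\rho_2\qquad\text{a.e.}
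\end{equation}
Let $\mathcal N$ be a negligible set outside of which~\eqref{e:order} holds and each $\phi_l$ is differentiable with gradient $(-\rho_lb_l,\rho_l)$. Along a level curve of $\phi_k$ given by Lemma~\ref{l:level}, the derivative of $\phi_l$ is $\rho_l(b_k-b_l)$.

Take such a curve $\gamma_2$ for $\phi_2$. By~\eqref{e:order}, $\phi_0$ is equal to a constant $c_*$ along $\gamma_2$, while $\phi_1$ increases at rate at least $c$. Next take such a curve $\gamma_0$ for $\phi_0$, at a level different from $c_*$. The two curves never meet, and $\phi_1$ is constant along $\gamma_0$.

Since $\phi_1$ is nondecreasing in $x$, the difference $\phi_1(t,\gamma_2(t))-\phi_1(t,\gamma_0(t))$ cannot change sign. But it tends to $\pm\infty$ as $t\to\pm\infty$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t:trace}: existence of traces}\label{s:trace}
\begin{proof}[Proof of Theorem~\ref{t:trace}]
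{\sc Step 1:} we blow up at a typical boundary point. At $\mathcal H^1$-a.e.\ $P\in\partial\Omega$ the following holds.
\begin{itemize}
\item[i.] As $r\to0$, the sets $\Omega_r=(\Omega-P)/r$ converge to the half-plane $H=\{y:y\cdot\vec n(P)<0\}$, and $\mathcal H^1\llcorner\partial\Omega_r$ converges weakly$^*$ to $\mathcal H^1\llcorner\partial H$.
\item[ii.] For every $E\in\mathcal F$, $P$ is a Lebesgue point of $\Tr(E(u),\partial\Omega)$. We call $\tau_E$ the value at $P$.
\item[iii.] For every $E\in\mathcal F$ we have $|\Div E(u)|(\Omega\cap B_r(P))=o(r)$.
\end{itemize}
Property iii holds because a finite measure concentrated on $\Omega$ has zero one-dimensional density at $\mathcal H^1$-a.e.\ point of $\partial\Omega$, see~\cite[Theorem 2.56]{AFP}.

Fix such a point and set $u_r(y)=u(P+ry)$. By iii and Theorem~\ref{t:cc}, every sequence $r_n\to0$ has a subsequence along which $u_{r_n}$ generates a Young measure $\pi$ on $H$ satisfying~\eqref{e:comm}. We rescale~\eqref{e:gg} and pass to the limit using i--iii. This gives
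\begin{equation}\label{e:half}
\int_H\nabla\varphi\cdot\langle\pi_y,E\rangle\,dy=\tau_E\int_{\partial H}\varphi\,d\mathcal H^1\qquad\forall\,\varphi\in C_c^\infty(\R^2),\ E\in\mathcal F.
\end{equation}

{\sc Step 2:} we glue two blow-ups. Let $\pi$ and $\pi'$ be obtained in this way from any two sequences. Define $\hat\pi_y=\pi_y$ for $y\in H$ and $\hat\pi_y=\pi'_{-y}$ for $y\in-H$. Applying~\eqref{e:half} to $\pi'$ and to the test function $y\mapsto\varphi(-y)$, we get
\[
\int_{-H}\nabla\varphi\cdot\langle\hat\pi_y,E\rangle\,dy=-\tau_E\int_{\partial H}\varphi\,d\mathcal H^1 .
\]
Adding~\eqref{e:half}, we obtain $\Div\langle\hat\pi,E\rangle=0$ in $\R^2$. The relation~\eqref{e:comm} is pointwise, so $\hat\pi$ satisfies it too.

By Proposition~\ref{p:liou}, $\pi$ and $\pi'$ are both equal to one constant Dirac mass. Hence the whole family $u_r$ converges in $L^1_\loc(H)$ to a constant, which we call $u^\partial(P)$. This is~\eqref{e:trace}. Finally, \eqref{e:half} gives $\tau_E=E(u^\partial(P))\cdot\vec n(P)$. This proves~\eqref{e:renorm} for every $E$, since any given pair can be added to $\mathcal F$.
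\end{proof}

We now draw some consequences for entropy solutions. By~\eqref{e:dom}, Theorem~\ref{t:trace} applies to them in every bounded Lipschitz subdomain of $(0,T)\times\R$.

\begin{lemma}\label{l:time}
Every entropy solution belongs to $C([0,T];L^1_\loc(\R))$. If entropy solutions $u_n$ converge to $u$ in $L^1_\loc((0,T)\times\R)$, then $u$ is an entropy solution and $u_n(t)\to u(t)$ in $L^1_\loc(\R)$ for every $t\in(0,T)$.
\end{lemma}
\begin{proof}
By~\eqref{e:cl}, $u$ has a weakly$^*$ continuous representative on $[0,T]$. Apply Theorem~\ref{t:trace} in $(s,t)\times(-R,R)$, with $0\le s<t\le T$. Formula~\eqref{e:renorm} for the linear entropies shows that the traces on the horizontal sides are $u(s)$ and $u(t)$. The same formula for $E_*$ gives
\[
\int\varphi\,\eta_*(u(t))\,dx-\int\varphi\,\eta_*(u(s))\,dx=\int_s^t\!\!\int\varphi'q_*(u)-\int_{(s,t)\times\R}\varphi\,d\nu\qquad\forall\,\varphi\in C_c^\infty(\R).
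\]
Thus $\eta_*(u(t))$ is also weakly$^*$ continuous, and strong continuity follows from~\eqref{e:rel}.

In the second statement, $u$ is clearly an entropy solution and $u_n(t)\to u(t)$ weakly$^*$. Write the above identity for $u_n$ and $\varphi\ge0$, drop the last term, and average over $s\in(t-\delta,t)$. Letting $n\to\infty$ and then $\delta\to0$, we get $\limsup_n\int\varphi\,\eta_*(u_n(t))\le\int\varphi\,\eta_*(u(t))$. We conclude again by~\eqref{e:rel}.
\end{proof}

We call $(v,v',s)$ an \emph{admissible jump} if $v\ne v'$ and the function equal to $v$ for $x<st$ and to $v'$ for $x>st$ is an entropy solution with values in $K$. In this case $|s|\le\hat\lambda$ and $\mathcal D(v,v',s)\le0$.

If $\mathcal D(v,v',s)=0$, then by~\eqref{e:dom} the jump conserves all entropies, which contradicts Proposition~\ref{p:liou}. By compactness, for every $\eps_0>0$ there is $c(\eps_0)>0$ such that
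\begin{equation}\label{e:large}
\mathcal D(v,v',s)\le-c(\eps_0)\qquad\text{for all admissible jumps with }|v-v'|\ge\eps_0 .
\end{equation}

Let $u$ be an entropy solution and $h$ a Lipschitz curve. Theorem~\ref{t:trace} provides traces $u^-(t)$ and $u^+(t)$ on the left and on the right of $\Gamma_h$. For a.e.\ $t$,
\begin{equation}\label{e:blow}
u(t+rs,h(t)+ry)\longrightarrow u^-(t)\mathbf 1_{\{y<\dot h(t)s\}}+u^+(t)\mathbf 1_{\{y>\dot h(t)s\}}\qquad\text{in $L^1_\loc(\R^2)$ as $r\to0^+$.}
\end{equation}
In particular, either $u^-(t)=u^+(t)$ or $(u^-(t),u^+(t),\dot h(t))$ is an admissible jump.

\section{Proof of Theorem~\ref{t:main}: a single front}\label{s:front}
Fix $\alpha_1,\alpha_2$ with $\lambda_1(d)<\alpha_1<\alpha_2<\lambda_2(d)$. We consider a front with left and right states $u_L,u_R$ close to $d$, and two weights $a_L,a_R>0$. We set
\[
E_L=(\eta_L,q_L)=a_L\big(\eta_*(\cdot|u_L),q_*(\cdot|u_L)\big),\qquad E_R=(\eta_R,q_R)=a_R\big(\eta_*(\cdot|u_R),q_*(\cdot|u_R)\big).
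\]
Given an entropy solution $u$ and a curve $h$, let
\[
E^h(u)=E_L(u)\mathbf 1_{\{x<h(t)\}}+E_R(u)\mathbf 1_{\{x>h(t)\}} .
\]
If $h$ is Lipschitz continuous, \eqref{e:gg} and~\eqref{e:renorm} give
\begin{equation}\label{e:front}
\Div E^h(u)\le D(u^-,u^+,\dot h)\,dt\llcorner\Gamma_h,\qquad D(v,v',s):=a_RF_s(v'|u_R)-a_LF_s(v|u_L).
\end{equation}
For an admissible jump, the Rankine--Hugoniot condition yields
\begin{equation}\label{e:split}
D(v,v',s)=D(v,v,s)+a_R\mathcal D(v,v',s).
\end{equation}
We only treat fronts of the first family. Those of the second are reduced to them by the symmetry $x\mapsto-x$, which preserves all our assumptions.

\subsection{Pointwise estimates}
The proof of the next lemma is given in \S~\ref{ss:shock}.

\begin{lemma}\label{l:shock}
There is $A_0$ such that for every $A\ge A_0$ there is $\eps_1>0$ with the following property. Assume that
\[
|u_L-d|\le\eps_1,\qquad0<\sigma\le\eps_1,\qquad u_R=Z(\sigma,u_L),\qquad a_L=(1+\beta)a_R,\qquad\tfrac12A\sigma\le\beta\le2A\sigma,
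\]
and set $\Pi=\{v\in K:\eta_L(v)\le\eta_R(v)\}$. Then:
\begin{itemize}
\item[i.] $D(v,v,\alpha_1)\le0$ for every $v\in\Pi$;
\item[ii.] there is $L>\hat\lambda+|\alpha_1|$ such that $D(v,v,-L)\le0$ for every $v\in K\setminus\Pi$;
\item[iii.] $D(v,v',s)\le0$ for every admissible jump with $v\in\Pi$ and $s\le\alpha_1$.
\end{itemize}
The same $A_0$ works if $K$ is replaced by a smaller neighbourhood of $d$.
\end{lemma}

We set $\iota=1$ in case (a) of Theorem~\ref{t:main}, and $\iota=0$ in case (b).

\begin{lemma}\label{l:rar}
We can choose $A\ge A_0$, and the radius $r_0$ in case {\rm(a)}, so that the following holds. Let $u_L$ be close to $d$, let $\sigma>0$ be small, and assume $u_R=\Psi_1(\sigma,u_L)$ and $a_L=e^{\iota A\sigma}a_R$. If $h$ is a straight line with speed $\lambda_1(u_L)$, then every entropy solution satisfies
\[
\Div E^h(u)\le Ca_R\,\sigma^2\,dt\llcorner\Gamma_h .
\]
\end{lemma}
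\begin{proof}
Let $s=\lambda_1(u_L)$. By~\eqref{e:front} and~\eqref{e:split} it suffices to estimate $D(v,v,s)$ for $v\in K$. The derivative of $F_s(v|v')$ with respect to $v'$ in the direction $r_1(v')$ is
\begin{equation}\label{e:der}
-\ell_1(v')\cdot\big(f(v)-f(v')-s(v-v')\big).
\end{equation}
Therefore
\[
D(v,v,s)=-a_R\,\sigma\big[\ell_1(u_L)\cdot f(v|u_L)+\iota AF_s(v|u_L)\big]+O(a_R\sigma^2).
\]
In case (b) the bracket is nonnegative by assumption, and we take $A=A_0$.

In case (a) we take the constant $A_0$ corresponding to a fixed closed ball around $d$. We write $v-u_L=pr_1+zr_2$ and $y=(p,z)$, with all coefficients evaluated at $u_L$. Then
\[
\ell_1\cdot f(v|u_L)=\tfrac12\mu p^2+O(|z||y|+|y|^3),\qquad F_s(v|u_L)=\tfrac12(\lambda_2-\lambda_1)z^2+O(|y|^3).
\]
The bracket is nonnegative if we choose first $A$ large and then $r_0$ small.
\end{proof}

From now on $A$ and $r_0$ are fixed. The main result of this section is the existence of a shift for shocks.

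\begin{proposition}\label{p:shift}
Let $u_L,u_R,a_L,a_R$ and $L$ be as in Lemma~\ref{l:shock}. Let $u$ be an entropy solution, $0\le t_0<t_1<T$ and $x_0\in\R$. Then there is a Lipschitz function $h$ on $[t_0,t_1]$ such that $h(t_0)=x_0$, $-L\le\dot h\le\alpha_1$ and
\[
\Div E^h(u)\le0\qquad\text{in }(t_0,t_1)\times\R .
\]
\end{proposition}

We construct approximate shifts in \S~\ref{ss:scheme} and pass to the limit in \S~\ref{ss:limit}.

\subsection{Approximation scheme}\label{ss:scheme}
For $y\in\R$ we denote by $E^y=(\eta^y,q^y)$ the field corresponding to the vertical line $h\equiv y$. Fix $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-L-1,L+1]$. For a function $U\in C([0,1];L^1_\loc)$ with values in $K$, we define the cost of one step as
\begin{equation}\label{e:cost}
\mathcal J(U)=\min_{-L\le y\le\alpha_1}\int\chi\,\eta^y(U(1))\,dx-\int\chi\,\eta^0(U(0))\,dx-\int_0^1\!\!\int\chi'q^0(U)\,dx\,dt .
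\end{equation}
The functional $\mathcal J$ is bounded. By Lemma~\ref{l:time}, it is continuous along sequences of entropy solutions that converge in $L^1_\loc(\R^2)$.

\begin{lemma}\label{l:elem}
Assume that $U$ is either constant, or a translate of an admissible jump $(v,v',s)$ with $s\le\alpha_1$. Then $\mathcal J(U)\le0$.
\end{lemma}
\begin{proof}
We define a path $\gamma$ starting from the origin. As long as it is not on the jump line, it moves with speed $\alpha_1$ if $U\in\Pi$ and with speed $-L$ otherwise. If it reaches the line, or starts on it, there are two cases. If $v\in\Pi$, it follows the line from then on. If $v\notin\Pi$, it moves with speed $-L<s$ from then on, and so stays in the region where $U=v$.

By Lemma~\ref{l:shock} and~\eqref{e:front}, $\Div E^\gamma(U)\le0$. We test this inequality with $\chi$, which equals $1$ near the path. The expression in~\eqref{e:cost} is then nonpositive for $y=\gamma(1)$.
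\end{proof}

Let $\tau=\tau_n=(t_1-t_0)/n$ and $s_k=t_0+k\tau$. Starting from $x_0$, we define recursively
\[
U_k(t,x)=u(s_k+\tau t,x_k+\tau x),\qquad x_{k+1}=x_k+\tau y_k,
\]
where $y_k$ attains the minimum in $\mathcal J(U_k)$. For $t\in[s_k,s_{k+1})$ we set
\[
h_n(t)=x_k,\qquad P_n(t)=(s_k,x_k),\qquad c_n(t)=\mathcal J(U_k).
\]

Let $\varphi\in C_c^\infty((t_0,t_1)\times\R)$ be nonnegative, and let $\chi_k(x)=\chi((x-x_k)/\tau)$. On the support of $1-\chi_k$ the fields $E^{x_k}(u)$ and $E^{x_{k+1}}(u)$ coincide and have nonpositive divergence. Testing with $\varphi(1-\chi_k)$ on $[s_k,s_{k+1}]$, we get
\begin{align*}
&\int\varphi\,\eta^{x_{k+1}}(u)\,dx\Big|_{s_{k+1}}-\int\varphi\,\eta^{x_k}(u)\,dx\Big|_{s_k}-\int_{s_k}^{s_{k+1}}\!\!\int(1-\chi_k)\,\nabla\varphi\cdot E^{x_k}(u)\\
&\qquad\le\int\varphi\chi_k\,\eta^{x_{k+1}}(u)\,dx\Big|_{s_{k+1}}-\int\varphi\chi_k\,\eta^{x_k}(u)\,dx\Big|_{s_k}-\int_{s_k}^{s_{k+1}}\!\!\int\varphi\chi_k'\,q^{x_k}(u).
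\end{align*}
Removing the factor $1-\chi_k$ on the left produces an error $O(\tau^2)$. So does replacing $\varphi$ by the constant $\varphi(s_k,x_k)$ on the right. After this replacement the right hand side equals $\tau\varphi(s_k,x_k)\mathcal J(U_k)$. Summing over $k$, we arrive at
\begin{equation}\label{e:approx}
-\iint\nabla\varphi\cdot E^{h_n}(u)\,dx\,dt\le\|\varphi\|_{L^\infty}\int_{t_0}^{t_1}c_n^+(t)\,dt+O(\tau_n).
\end{equation}

\subsection{Passage to the limit}\label{ss:limit}
Up to a subsequence, $h_n$ converges uniformly to a Lipschitz function $h$ with $h(t_0)=x_0$ and $-L\le\dot h\le\alpha_1$. By~\eqref{e:approx} and dominated convergence, Proposition~\ref{p:shift} follows if we show that, along a further subsequence,
\begin{equation}\label{e:claim}
\limsup_{n\to\infty}c_n(t)\le0\qquad\text{for a.e. }t\in(t_0,t_1).
\end{equation}

{\sc Step 1:} we estimate the dissipation away from $\Gamma_h$. Let $\nu'$ be the restriction of $\nu$ to the complement of $\Gamma_h$. It is finite on bounded sets and $\nu'(\Gamma_h)=0$.

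Fix $R\in\mathbb N$. The balls $B_{R\tau_n}(s_k,x_k)$ overlap at most $2R+1$ times, because the times $s_k$ are $\tau_n$ apart. They are contained in the $\delta_n$-neighbourhood $O_n$ of $\Gamma_h$, where $\delta_n=R\tau_n+\|h_n-h\|_{L^\infty}\to0$. Hence
\[
\int_{t_0}^{t_1}\frac{\nu'(B_{R\tau_n}(P_n(t)))}{\tau_n}\,dt=\sum_k\nu'\big(B_{R\tau_n}(s_k,x_k)\big)\le(2R+1)\,\nu'(O_n)\longrightarrow0 .
\]
By a diagonal argument we can pass to a subsequence such that, for a.e.\ $t$,
\begin{equation}\label{e:small}
\nu'\big(B_{R\tau_n}(P_n(t))\big)=o(\tau_n)\qquad\text{for every }R .
\end{equation}

{\sc Step 2:} we identify the blow-ups. Fix $t\in(t_0,t_1)$ such that~\eqref{e:blow} and~\eqref{e:small} hold, and let $U^n(y)=u(P_n(t)+\tau_ny)$. Then $c_n(t)=\mathcal J(U^n)$. Every subsequence has a further subsequence along which one of the following cases occurs.

In the first case, $(P_n(t)-(t,h(t)))/\tau_n$ converges. By~\eqref{e:blow}, $U^n$ converges in $L^1_\loc(\R^2)$ either to a constant or to a translate of an admissible jump with speed $\dot h(t)\le\alpha_1$.

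In the second case, $|h_n(t)-h(t)|/\tau_n\to\infty$. Since $h$ is Lipschitz continuous, for each $R$ the ball $B_{R\tau_n}(P_n(t))$ does not meet $\Gamma_h$ when $n$ is large. By~\eqref{e:small} and~\eqref{e:dom}, the measures $\Div E(U^n)$ tend to zero in total variation on bounded sets, for every $E\in\mathcal F$. By Theorem~\ref{t:cc} and Proposition~\ref{p:liou}, a subsequence of $U^n$ converges to a constant in $L^1_\loc(\R^2)$.

In both cases, the continuity of $\mathcal J$ and Lemma~\ref{l:elem} give $\lim\mathcal J(U^n)\le0$ along the subsequence. This proves~\eqref{e:claim}, and hence Proposition~\ref{p:shift}.\qed

\subsection{Proof of Lemma~\ref{l:shock}}\label{ss:shock}
We may assume $a_R=1$. In this proof the constants $C$ and the terms $O(\cdot)$ do not depend on $A$, and they remain valid if $K$ is made smaller. We take $A$ large, and then $\eps_1$ small in terms of $A$ and $K$. Unless otherwise indicated, $r_i,\ell_i,\lambda_i,\mu$ are evaluated at $u_L$. We write $v-u_L=pr_1+zr_2$ and $y=(p,z)$.

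{\sc Step 1:} we locate $\Pi$. The function $\eta_*(v|u_L)-\eta_*(v|u_R)$ is affine in $v$, and it equals $-\sigma p+O(\sigma^2)$ on $K$. Hence
\[
\beta\,\eta_*(v|u_L)\le\sigma p+C\sigma^2\qquad\text{on }\Pi .
\]
By~\eqref{e:rel}, this implies $|y|\le C/A$, and therefore $\eta_*(v|u_L)\ge\frac12(1-C/A)p^2$. If $p>\sqrt\sigma$, we also have $\sigma\le Cp/A$. We conclude that, on $\Pi$,
\begin{equation}\label{e:pi}
|y|\le C/A,\qquad\text{and}\qquad\beta p\le\tfrac94\sigma\quad\text{if }p>\sqrt\sigma .
\end{equation}

{\sc Step 2:} we expand $D$ along small shocks. For $v\in\Pi$ and $0\le\theta\le\theta_0$, with $\theta_0$ small, let $s=s(\theta,v)$ and
\[
G=D(v,Z(\theta,v),s)=G_0-\beta F_s(v|u_L),\qquad G_0=F_s(Z(\theta,v)|u_R)-F_s(v|u_L).
\]
We use the notation
\[
j=\theta-\sigma,\qquad\bar\theta=\theta+\sigma,\qquad\omega=|y|+\bar\theta,\qquad\mathcal Q=\sigma|y|^2+\bar\theta j^2 .
\]
By the Rankine--Hugoniot condition and~\eqref{e:hug},
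\[
G_0=-\theta^3g(\theta,v)+\sigma H,\qquad\text{where }\ \sigma H=F_s(v|u_R)-F_s(v|u_L).
\]
Here $H$ is a smooth function of $(y,\theta,\sigma,u_L)$.

From its definition, $G_0=O(|y|^2+j^2)$. Thus $G_0=\mathcal R[-\theta^3g]+\sigma\mathcal R[H]$, where $\mathcal R$ denotes the remainder of the first order Taylor expansion in $(y,\theta)$ at $(0,\sigma)$.

By~\eqref{e:hug}, $s-\lambda_1=\mu(p-\theta/2)+O(|z|+|y|^2+\theta^2)$. Using~\eqref{e:der}, we find that at $\sigma=0$
\[
H=\ell_1\cdot f(v|u_L)+(\lambda_1-s)p=-\tfrac\mu2p^2+\tfrac\mu2p\theta+O(|z||y|)+O(|y|^3+\theta^3).
\]
This determines the Hessian of $H$ in $(y,\theta)$ up to an error $O(\omega)$. Hence
\[
\mathcal R[H]=-\tfrac\mu2p^2+\tfrac\mu2pj+O(|z||y|)+O\big(\omega(|y|^2+j^2)\big).
\]
Next, $\mathcal R[\theta^3]=j^2(\theta+2\sigma)$ and $g-\mu/12=O(\omega)$, so that
\[
\mathcal R[-\theta^3g]=-\tfrac\mu{12}j^2(\theta+2\sigma)+O\big(\omega\bar\theta j^2+\bar\theta^2|y||j|+\bar\theta^3|y|^2\big).
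\]
Since $\bar\theta\le2\sigma+|j|$, the last error is $O(\omega\mathcal Q)$.

Finally, $F_{\lambda_1}(v|u_L)=\frac12(\lambda_2-\lambda_1)z^2+\frac\mu3p^3+O(|z||y|^2+|y|^4)$, and therefore
\begin{align*}
-F_s(v|u_L)&=-\tfrac12(\lambda_2-\lambda_1)z^2+\tfrac\mu6p^3-\tfrac\mu4\theta p^2+O\big(\omega z^2+|z|p^2+p^4+\omega\theta p^2\big)\\
&\le-\tfrac14(\lambda_2-\lambda_1)z^2+\tfrac\mu6p^3+Cp^4
\end{align*}
if $\omega$ is small. By~\eqref{e:pi} we have $\beta p^4\le C\mathcal Q/A$. Also, $C\sigma|z||y|\le\frac18(\lambda_2-\lambda_1)\beta z^2+C\mathcal Q/A$. Collecting terms, we obtain
\begin{equation}\label{e:G}
G\le\mu X-\tfrac18(\lambda_2-\lambda_1)\beta z^2+C\Big(\omega+\frac1A\Big)\mathcal Q,
\end{equation}
where
\[
X=-\frac\sigma2p^2+\frac\sigma2pj-\frac{j^2(\theta+2\sigma)}{12}+\frac\beta6p^3 .
\]

{\sc Step 3:} we show that $X\le-\frac1{50}(\sigma p^2+\bar\theta j^2)$. If $p\le\sqrt\sigma$, then $\beta p^3/6\le A\sqrt\sigma\,\sigma p^2$. The inequality $\frac12pj\le\frac7{16}p^2+\frac17j^2$ gives
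\[
X\le-\big(\tfrac1{16}-A\sqrt\sigma\big)\sigma p^2-\tfrac1{42}\bar\theta j^2,
\]
which suffices. If $p>\sqrt\sigma$, then~\eqref{e:pi} gives
\[
X\le-\tfrac18\sigma p^2+\tfrac12\sigma pj-\tfrac1{12}\bar\theta j^2 .
\]
When $j\le p/8$, the middle term is at most $\sigma p^2/16$. When $j>p/8$, we have $\bar\theta>\sqrt\sigma/8$, and the middle term is at most $4\sigma j^2\le32\sqrt\sigma\,\bar\theta j^2\le\bar\theta j^2/24$. This proves the claim.

By~\eqref{e:G}, if $A$ is large and $\theta_0$ is small we get
\begin{equation}\label{e:Gneg}
G\le-\frac{\mu}{100}\,\mathcal Q\qquad\text{for all }v\in\Pi,\ 0\le\theta\le\theta_0 .
\end{equation}

{\sc Step 4:} we conclude. Taking $\theta=0$ in~\eqref{e:Gneg}, we find $D(v,v,\lambda_1(v))<0$ on $\Pi$. For all $s,s'$ we have
\[
D(v,v,s)=D(v,v,s')+(s-s')(\eta_L-\eta_R)(v).
\]
Since $\lambda_1(v)<\alpha_1$ on $\Pi$ by~\eqref{e:pi}, it follows that $D(v,v,\alpha_1)<0$ on $\Pi$. This is i.

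The same strict inequality holds in a neighbourhood of the compact set $\Pi$. On the rest of $K$, the function $\eta_L-\eta_R$ has a positive lower bound. The above identity then gives ii for $L$ large.

As for iii, there is $\eps_0>0$ such that every admissible jump with $v\in\Pi$, $s\le\alpha_1$ and $|v-v'|<\eps_0$ has the form $v'=Z(\theta,v)$ with $0<\theta\le\theta_0$. For these jumps we use~\eqref{e:Gneg}. For the others, \eqref{e:split} and~\eqref{e:large} give $D(v,v',s)\le CA\sigma-c(\eps_0)$, which is negative if $\eps_1$ is small.\qed

\section{Proof of Theorem~\ref{t:main}: uniqueness and stability}\label{s:uni}
We show that an entropy solution that starts close to a function with small total variation remains close to such functions. For $R>\hat\lambda T$ we set $I(t)=(-R+\hat\lambda t,R-\hat\lambda t)$.

\begin{proposition}\label{p:bv}
There are constants $\eps_2,C_2>0$ with the following property. Let $u$ be an entropy solution, and let $\bar u$ satisfy $\bar u(-\infty)=d$ and $\TV\bar u\le\eps\le\eps_2$. Then for every $R>\hat\lambda T$ and every $t\in[0,T]$ there is a function $\psi$ such that
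\[
\psi(-\infty)=d,\qquad\TV\psi\le C_2\eps,\qquad\|u(t)-\psi\|_{L^2(I(t))}\le C_2\|u(0)-\bar u\|_{L^2(I(0))}.
\]
\end{proposition}
\begin{proof}
{\sc Step 1:} we define a compact family of comparison functions. A \emph{configuration} $\cc$ is a list of $N\ge0$ fronts, with families $i_k\in\{1,2\}$, strengths $\sigma_k$ and positions $-R\le x_1\le\dots\le x_N\le R$. Its states are $\psi_0=d$ and $\psi_k=\Psi_{i_k}(\sigma_k,\psi_{k-1})$. Two fronts $k<l$ are \emph{approaching} if $i_k>i_l$, or if $i_k=i_l$ and one of the two strengths is negative.

Let $Q$ be the sum of $|\sigma_k\sigma_l|$ over all approaching pairs. With $\kappa=4C_1$ and a parameter $\delta>0$, we set
\[
\Upsilon=\sum_k|\sigma_k|+\kappa Q,\qquad\mathcal G=N+\frac1{\delta^2}\Big(\sum_k(\sigma_k^+)^2+\kappa Q\Big).
\]
Let $m(\sigma)=\sigma^-+\iota\sigma^+$. The weights are
\[
a_k=\exp\Big(A\sum_{l>k,\ i_l=1}m(\sigma_l)+A\sum_{l\le k,\ i_l=2}m(\sigma_l)+A\kappa Q\Big),\qquad k=0,\dots,N .
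\]
Let $\psi_\cc$ and $a_\cc$ be the functions equal to $\psi_k$ and $a_k$ on $(x_k,x_{k+1})$, where $x_0=-\infty$ and $x_{N+1}=+\infty$. We define
\[
W(t,\cc)=\int_{I(t)}a_\cc\;\eta_*(u(t)|\psi_\cc)\,dx .
\]

By sampling $\bar u$ and solving the Riemann problems at the jumps, we find a configuration $\cc_0$ such that $\Upsilon(\cc_0)\le C_3\eps$ and $\|\psi_{\cc_0}-\bar u\|_{L^2(I(0))}\le\delta$. Here $C_3$ depends only on the system. Let
\[
\mathcal P=\{\cc:\ \Upsilon(\cc)\le C_3\eps,\ \mathcal G(\cc)\le\mathcal G(\cc_0)\}.
\]
The number of fronts is bounded on $\mathcal P$. Hence $\mathcal P$ is a finite union of compact sets, on each of which $\Upsilon$, $\mathcal G$ and $W$ are continuous. By Lemma~\ref{l:time}, the function
\[
W_{\min}(t)=\min_{\cc\in\mathcal P}W(t,\cc)
\]
is continuous on $[0,T]$. If $\eps_2$ is small, then $1\le a_k\le2$ on $\mathcal P$. Moreover each front, with its two adjacent weights, satisfies the assumptions of Lemma~\ref{l:shock}, of Lemma~\ref{l:rar}, or of their reflected versions.

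{\sc Step 2:} we select a minimizer. Fix $t_0\in[0,T)$. Among the minimizers of $W(t_0,\cdot)$, choose one, $\cc$, for which $\mathcal G$ is smallest. We claim that:
\begin{itemize}
\item[i.] no front has zero strength;
\item[ii.] $\sigma_k\le2\delta$ for every $k$;
\item[iii.] no two consecutive fronts at the same position are approaching.
\end{itemize}
In each case we modify $\cc$ without changing $\psi_\cc$ and without increasing $a_\cc$ or $\Upsilon$, while $\mathcal G$ strictly decreases. This contradicts the choice of $\cc$.

If i fails, we delete the front. If ii fails, we split the front into two equal rarefactions at the same position. This does not affect $Q$, $\Upsilon$ or $a_\cc$, and it changes $\mathcal G$ by $1-\sigma_k^2/(2\delta^2)<0$.

Suppose that i holds and iii fails for two fronts with strengths $\sigma',\sigma''$. We replace them by the two waves that solve the corresponding Riemann problem. Then $N$ is unchanged. By~\eqref{e:glimm} and the smallness of $\Upsilon$, the potential $Q$ decreases by at least $|\sigma'\sigma''|/2$, as in Glimm's theorem. On the other hand, each of the sums
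\[
\sum_k|\sigma_k|,\qquad\sum_{i_k=1}m(\sigma_k),\qquad\sum_{i_k=2}m(\sigma_k),\qquad\sum_k(\sigma_k^+)^2
\]
increases by at most $C_1|\sigma'\sigma''|$. For the first three sums this holds because $|\cdot|$ and $m$ are subadditive and $1$-Lipschitz. For the last one, note that if the two fronts belong to the same family then one of them is a shock, so $(\sigma'+\sigma'')^+\le\max\{(\sigma')^+,(\sigma'')^+\}$.

Since $\kappa=4C_1$, both $\Upsilon$ and $\mathcal G$ strictly decrease. So does the weight on every interval of positive length. The claim is proved.

{\sc Step 3:} we move the fronts of $\cc$ for a short time. Each front follows a curve $h_k$ starting at $(t_0,x_k)$. A $1$-rarefaction moves with speed $\lambda_1(\psi_{k-1})$, and a $2$-rarefaction with speed $\lambda_2(\psi_k)$. A shock follows the curve given by Proposition~\ref{p:shift} or by its reflected version. Thus all $1$-fronts have speed at most $\alpha_1$, and all $2$-fronts have speed at least $\alpha_2$.

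By i and iii, two consecutive fronts at the same position are either a $1$-front followed by a $2$-front, or two rarefactions of the same family. In both cases they separate at once. Hence there is $t_1>t_0$ such that $h_1<\dots<h_N$ on $(t_0,t_1)$.

Let $\psi(t,x)$ and $a(t,x)$ be the resulting piecewise constant functions. Every point of the strip $(t_0,t_1)\times\R$ has a neighbourhood that meets at most one curve. By~\eqref{e:ei}, Lemma~\ref{l:rar} and Proposition~\ref{p:shift},
\[
\partial_t\big(a\,\eta_*(u|\psi)\big)+\partial_x\big(a\,q_*(u|\psi)\big)\le C\sum_k(\sigma_k^+)^2\,dt\llcorner\Gamma_{h_k}
\]
in this strip. By ii, $\sum_k(\sigma_k^+)^2\le2\delta\Upsilon\le C\delta$.

We integrate over the trapezoid with sections $I(t)$. The lateral terms have the favourable sign by~\eqref{e:rel}. We obtain
\[
W(t,\cc(t))\le W(t_0,\cc)+C\delta(t-t_0),\qquad t_0<t<t_1 .
\]
Here $\cc(t)\in\mathcal P$ has the same families and strengths as $\cc$, and its positions are the projections of $h_k(t)$ on $[-R,R]$. The constant $C$ does not depend on $\cc$, $t_0$ or $\delta$.

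{\sc Step 4:} we conclude. By Step 3, the upper right derivative of the continuous function $W_{\min}$ is at most $C\delta$ at every $t_0\in[0,T)$. Hence
\[
W_{\min}(t)\le W(0,\cc_0)+C\delta t\le C\big(\|u(0)-\bar u\|^2_{L^2(I(0))}+\delta^2+\delta T\big).
\]
The profile of a minimizer at time $t$ equals $d$ on $(-\infty,-R)$ and has total variation at most $C\eps$. We let $\delta\to0$, and apply Helly's theorem and~\eqref{e:rel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $\eps\le\eps_2$ such that $C_2\eps\le\eps_*$.

{\sc Uniqueness:} let $u(0)=\bar u$. We apply Proposition~\ref{p:bv} and let $R\to\infty$. This gives $\TV u(t)\le C_2\eps\le\eps_*$ for every $t$. By~\eqref{e:cl}, it follows that $\|u(t)-u(s)\|_{L^1}\le C|t-s|$, and in particular $u(t)-d\in L^1$. Theorem~\ref{t:bg} yields $u(t)=S_t\bar u$.

{\sc Stability:} let $u_n(0)\to\bar u$ in $L^1_\loc$. By~\eqref{e:cl} and the Ascoli theorem, every subsequence has a further subsequence such that $u_n(t)$ converges weakly$^*$ to some $u(t)$ for every $t$. By Proposition~\ref{p:bv} and Helly's theorem, $\{u_n(t)\}$ is relatively compact in $L^1_\loc$ for every $t$. The convergence is therefore strong, and $u$ is an entropy solution with initial datum $\bar u$. By uniqueness $u(t)=S_t\bar u$, so the whole sequence converges.
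\end{proof}

\section{Applications to the isentropic Euler system}\label{s:euler}
We now consider
\begin{equation}\label{e:euler}
\partial_t\rho+\partial_x(\rho v)=0,\qquad\partial_t(\rho v)+\partial_x(\rho v^2+\rho^\gamma)=0,\qquad\gamma\ge1,
\end{equation}
with unknown $u=(\rho,\rho v)$ in $\mathcal V=\{\rho>0\}$. Let $c=\sqrt\gamma\,\rho^{(\gamma-1)/2}$ be the sound speed. Set $k=2c/(\gamma-1)$ if $\gamma>1$, and $k=\log\rho$ if $\gamma=1$. The Riemann coordinates are $w_1=v-k$ and $w_2=v+k$.

For $\gamma>1$, the usual notion of entropy solution~\cite{LPT} requires~\eqref{e:ei} only for the \emph{weak entropies}
\[
\eta^\zeta=\int_{w_1}^{w_2}\zeta(\xi)\,\big[(\xi-w_1)(w_2-\xi)\big]^{\varkappa}\,d\xi,\qquad\varkappa=\frac{3-\gamma}{2(\gamma-1)}>-\frac12,
\]
with $\zeta$ convex. We denote the corresponding pairs by $E^\zeta$. The choice $\zeta(\xi)=\xi^2$ gives a positive multiple of the mechanical energy.

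\begin{theorem}\label{t:euler}
Let $K\subseteq\{\rho>0\}$ be any compact set, and let $d$ be an interior point of $K$. Then the conclusions of Theorem~\ref{t:main} hold for~\eqref{e:euler}.

If $\gamma>1$ and $K=\{\underline w_i\le w_i\le\overline w_i,\ i=1,2\}$ with $\overline w_1<\underline w_2$, they also hold for solutions with values in $K$ that satisfy~\eqref{e:ei} only for the convex weak entropies.
\end{theorem}
\begin{proof}
The eigenvalues are $v\mp c$, and $\partial\lambda_i/\partial w_i=(\gamma+1)/4$. This gives (H1), and the mechanical energy satisfies (H2). For two states $u$ and $\hat u$, a direct computation shows that
\[
f(u|\hat u)=\big(0,\ \rho(v-\hat v)^2+\rho^\gamma-\hat\rho^\gamma-\gamma\hat\rho^{\gamma-1}(\rho-\hat\rho)\big).
\]
The second component is nonnegative, and the second component of $\nabla w_i(\hat u)$ is $1/\hat\rho$. Hence condition (b) holds, and the first statement follows.

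For the second statement, let $\zeta\in C_c^\infty(\R)$. The functions $C\xi^2\pm\zeta$ are convex for $C$ large, so the solutions under consideration satisfy~\eqref{e:ei} for $C'E_*\pm E^\zeta$. By Remark~\ref{r:dense}, it suffices to show that the pairs $E^\zeta$ and the constant pairs span a dense subspace of the entropy pairs on $K$.

An entropy on the rectangle $K$ is determined by its Goursat data on the sides $w_1=\overline w_1$ and $w_2=\underline w_2$. By the Riemann representation formula, the pair depends continuously on these data, from $W^{1,1}$ to $C(K)$, once the value of the flux at the common corner is fixed. Subtracting a constant pair and using linearity, we only need to obtain smooth data that vanish on one side and vanish near the corner on the other.

If $\zeta$ is supported in $(\underline w_2,\infty)$, then $E^\zeta=0$ on the side $w_2=\underline w_2$. On the other side,
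\[
\eta^\zeta(\overline w_1,w_2)=\int_{\underline w_2}^{w_2}\zeta(\xi)(\xi-\overline w_1)^\varkappa(w_2-\xi)^\varkappa\,d\xi .
\]
This is an Abel equation for $\zeta(\xi)(\xi-\overline w_1)^\varkappa$. For every smooth left hand side that vanishes near $\underline w_2$, it has a smooth solution that vanishes near $\underline w_2$. Data on the side $w_2=\underline w_2$ are obtained in the same way, with $\zeta$ supported in $(-\infty,\overline w_1)$.
\end{proof}

Theorem~\ref{t:euler} places no restriction on the size or the variation of the competing solution, but this solution must stay away from vacuum. We do not know whether the result extends to solutions that reach vacuum, or to solutions that satisfy the energy inequality alone.

\end{document}
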